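\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^{d-1}}
\newcommand{\p}{\partial}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\tU}{\tilde U}
\newcommand{\IS}{\mathcal I_S}
\newcommand{\IR}{\mathcal I_R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bD}{\mathbf D}
\newcommand{\be}{\mathbf e}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\title[Weak planar waves under large perturbations]{Time-asymptotic stability of weak planar Riemann solutions under large perturbations for a general $n\times n$ multi-D viscous system}
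\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Meng proved that the superposition of a weak planar viscous $1$-shock and a weak planar $n$-wave is stable under small $H^m$ perturbations, for a general viscous system with a convex entropy on $\R\times\T$. We allow perturbations that are arbitrarily large in $L^2$. For the same systems, data of any finite energy and of small enough oscillation generate a global smooth solution. It converges uniformly, up to shifts, to the viscous Riemann pattern, which may contain waves of all families. We also treat large oscillations. In particular, two weak extremal shocks attract every finite-energy weak solution with values in a given compact set, and the admissible strength does not depend on the data. The proofs combine $a$-contraction with shifts, partial regularity, and a Glimm-type potential at the level of $L^4\cap\dot H^1$.
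\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the $n\times n$ viscous system
\begin{equation}\label{sys}
\p_tU+\sum_{j=1}^d\p_jf_j(U)=\sum_{j=1}^d\p_j\bigl(B_j(U)\p_j\eta'(U)\bigr),\qquad x=(x_1,y)\in\Omega=\R\times\T ,
\end{equation}
where $n\ge2$, $d\ge1$ and the torus has measure one. The assumptions are those of Meng \cite{Meng}. The functions $f_j,B_j,\eta$ are smooth on an open convex set $\mathcal V\subset\R^n$. The matrices $\eta''$ and $B_j$ are positive definite, and $B_j$ need not be symmetric. There are entropy fluxes $q_j$ with $q_j'=\eta'f_j'$. The flux $f=f_1$ is strictly hyperbolic and genuinely nonlinear, which we need only near the state $U_-$ below. Its eigenvalues are $\la_1(U)<\dots<\la_n(U)$, and its right eigenvectors are normalized by $\nabla\la_i\cdot r_i=1$.

We measure the initial value $U_0$ and its end states $U_\pm$ by
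\[
E_0=\sum_\pm\|U_0-U_\pm\|^2_{L^2(\R_\pm\times\T)}<\infty,\qquad \de=|U_+-U_-| .
\]

\noindent\textbf{The wave pattern.}
For small $\de$, Lax's solution of the Riemann problem for $\p_tU+\p_1f(U)=0$ passes through states $U_-=\omega_0,\omega_1,\dots,\omega_n=U_+$, with $\de_i:=|\omega_i-\omega_{i-1}|\le C\de$. Let $\IS$ and $\IR$ be the sets of families that carry a shock and a rarefaction. For $i\in\IS$, let $\sigma_i$ be the speed and $\mathbf S_i$ the viscous profile. For $i\in\IR$, let $\mathbf R_i$ be the centered rarefaction. Given shifts $X_i(t)$, the expected asymptotic state is
\[
\mathbf U=U_-+\sum_{i\in\IS}\bigl(\mathbf S_i(x_1-\sigma_it+X_i(t))-\omega_{i-1}\bigr)+\sum_{i\in\IR}\bigl(\mathbf R_i(x_1/t)-\omega_{i-1}\bigr).
\]

\noindent\textbf{Stability under small perturbations.}
Single waves of general systems were studied by Goodman \cite{Go}, Szepessy--Xin \cite{SX} and Szepessy--Zumbrun \cite{SZ}, among others. Kang--Vasseur--Wang \cite{KVW} combined a shock with a rarefaction for the barotropic Navier--Stokes equations, by the method of $a$-contraction with shifts \cite{KVa}. Meng \cite{Meng} extended this to \eqref{sys}, for a $1$-shock followed by an $n$-shock or an $n$-rarefaction. There the perturbation is small in $H^m$ with $m>d/2$; see also Kwon--Meng--Vasseur \cite{KMV}. Recently He--Huang--Liu--Xu \cite{HHLX} treated a single rarefaction of any family under small $H^2$ perturbations, for $d=1$ and identity viscosity.

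\smallskip
\noindent\textbf{Stability under large perturbations.}
Kang--Vasseur \cite{KV} proved that weak Navier--Stokes shocks are contractive for perturbations of any size. Scalar versions are due to Kang \cite{K} and Kang--Oh \cite{KO}; see \cite{ZZ} for recent work on the Navier--Stokes equations. For general inviscid systems, Golding--Krupa--Vasseur \cite{GKV} proved the contraction of a weak extremal shock. We know of no corresponding result for general viscous systems. Even near a constant state, the general existence theorem of Hoff--Smoller \cite{HS} asks for a small $L^2$ norm.

\smallskip
\noindent\textbf{Results of the paper.}
Fix a smooth function $U^\sharp(x_1)$ equal to $U_\pm$ for $\pm x_1>1$. A \emph{global weak solution} is a distributional solution of \eqref{sys} with
$U-U^\sharp\in C([0,\infty);L^2)\cap L^2_{loc}([0,\infty);H^1)$.
Both of our theorems assert that there are $C^1$ shifts $X_i$, $i\in\IS$, with $X_i(0)=0$ and
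\begin{gather}
\sup_{t>0}\|U(t)-\mathbf U(t)\|_{L^2(\Omega)}^2+\sum_{i\in\IS}\de_i\int_0^\infty|\dot X_i|^2\,dt\le C(E_0+\de),\label{stab}\\
\lim_{t\to\infty}\ \sup_{x\in\Omega}|U(t,x)-\mathbf U(t,x)|=0,\qquad\lim_{t\to\infty}\dot X_i(t)=0.\label{conv}
\end{gather}

\begin{theo}\label{thm1}
For each $U_-\in\mathcal V$ there are $C,C_0,\ep_0>0$ with the following property. Suppose that $E_0$ is finite, of any size, and that
\begin{equation}\label{osc}
\|U_0-U_-\|_{L^\infty(\Omega)}\le\exp\bigl(-C_0(1+E_0)^2\bigr).
\end{equation}
Then \eqref{sys} has exactly one global weak solution with data $U_0$ and $|U-U_-|\le\ep_0$. It is smooth for $t>0$ and satisfies \eqref{stab} and \eqref{conv}, whatever the sets $\IS$ and $\IR$ are.
\end{theo}

\noindent\textit{Remark.} By Sobolev embedding, the data of \cite[Theorem 1.1]{Meng} satisfy $E_0\le1$ and \eqref{osc}. So Theorem \ref{thm1} contains the existence and convergence statements of that theorem. It asks for no derivative of the data, no smallness in $L^2$, and no restriction on the families.

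\smallskip
We turn to large oscillations. Call \eqref{sys} \emph{uniform} if $\mathcal V=\R^n$, the functions $f_j',B_j,\eta''$ and all their derivatives are bounded, and $B_j,\eta''$ are uniformly positive definite. Call $K$ \emph{admissible} if it is a compact convex neighborhood of $U_-$ in $\mathcal V$, or if $K=\R^n$ and the system is uniform. For a function $F$, write $F(U|V)=F(U)-F(V)-F'(V)(U-V)$. Put $q(U;V)=q_1(U)-q_1(V)-\eta'(V)\cdot(f(U)-f(V))$. For rarefactions we use the following condition.
\begin{itemize}
\item[$(R_i)$] There is $\La_i\in\R$ such that, for all $U\in K$ and all $V$ in a fixed neighborhood of $U_-$,
\[
\La_i\bigl(q(U;V)-\la_i(V)\eta(U|V)\bigr)\le\eta''(V)r_i(V)\cdot f(U|V).
\]
\end{itemize}

\begin{theo}\label{thm2}
For each $U_-\in\mathcal V$ and each admissible $K$ there are $\de_0,C>0$ with the following property. Let $U$ be any global weak solution with values in $K$. Assume one of the following:
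\begin{itemize}
\item[(A)] $\de(1+E_0)\le\de_0$, and the wave pattern is arbitrary;
\item[(B)] $\de\le\de_0$, $E_0$ is arbitrary, $\IS\subset\{1,n\}$, and $(R_i)$ holds for every $i\in\IR$.
\end{itemize}
Then $U$ is smooth for all large $t$ and satisfies \eqref{stab} and \eqref{conv}. If the system is uniform, a global weak solution exists for every $U_0$ with $E_0<\infty$.
\end{theo}

\begin{prop}\label{propR}
Conditions $(R_1)$ and $(R_n)$ hold for every system if $K$ is a small enough ball about $U_-$. For the barotropic Euler flux with a power-law pressure of exponent greater than one, they hold for every compact $K$ away from vacuum.
\end{prop}

\noindent\textit{Remarks.} 1) For the two-shock pattern of \cite{Meng}, case (B) has no smallness assumption on the perturbation. For the shock--rarefaction pattern, it covers at least every solution that stays in a fixed ball, whatever its energy.

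2) The proof of (B) uses simplicity and genuine nonlinearity only for the families present in the pattern. It therefore applies, with any compact $K$ away from vacuum, to the acoustic waves of the 3-D barotropic Brenner--Navier--Stokes system. That system has the form \eqref{sys} by \cite[Proposition 1.2]{Meng}.

3) For $d=1$, case (B) is uniform in the viscosity. If $B_1$ is replaced by $\nu B_1$, scaling turns the right side of \eqref{stab} into $C(E_0+\nu\de)$. Hence $K$-valued solutions converge in $L^2$, at each time, to the inviscid Riemann solution when $\nu$ and $E_0$ tend to zero at any relative rate.

4) The strongest statement one could hope for would have thresholds independent of $E_0$ in \eqref{osc} and in (A). We neither prove nor disprove it. Note also that for compact $K$, Theorem \ref{thm2} assumes that the solution stays in $K$. Theorem \ref{thm1} and the uniform case carry no such assumption.

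\smallskip
\noindent\textbf{Structure of the paper.}
Section \ref{s2} sets up the waves, the weight and the shifts. Section \ref{s3} deduces the theorems from an $L^2$ estimate and an amplitude estimate. These are proved in Sections \ref{s4} and \ref{s5}. The appendix contains the standard parabolic arguments and the proof of Proposition \ref{propR}.

\smallskip
\noindent\textbf{The method.}
As in \cite{KVW,Meng}, we differentiate a weighted version of the relative entropy of Dafermos and DiPerna. In case (B), we average in $y$ and use the weight to reduce each shock layer to a scalar problem, as Meng does for small perturbations. At large amplitude the cubic terms matter. After rescaling, the scalar problem is the same for every system, and it is exactly the nonlinear Poincar\'e inequality of \cite{KV}.

In case (A), the transversal components are controlled by weights of Goodman's type \cite{Go}. The resulting cubic terms are controlled by an interaction potential in the tradition of Glimm \cite{Gl} and Bony \cite{Bo}. The potential built on squares of characteristic components was used for small data in \cite{HHLX}, together with $L^p$ variants. We need it at large energy, where its contribution is of size $\de(1+E_0)^2$.

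A large $L^2$ bound does not prevent energy from concentrating and driving the solution out of $\mathcal V$. This is the main difficulty in Theorem \ref{thm1}. We build a second potential on the densities $u_j^4+\alpha|\p_1u_j|^2$, corrected by quintic terms. (Corrected densities are used in a similar way for dispersive equations in \cite{IT}.) The outcome is a \emph{linear} differential inequality whose coefficient is a multiple of the entropy dissipation. The dissipation then only has to be integrable in time, not small.

\smallskip
\noindent\textbf{Notations.}
The matrices $\eta''f_j'$ are symmetric. An affine change of the unknown, and the subtraction of an affine function from $\eta$, preserve the form of \eqref{sys}. We use them to arrange
\[
U_-=0,\quad\eta'(0)=0,\quad\eta''(0)=I,\quad f'(0)=\operatorname{diag}(\la_1,\dots,\la_n),\quad c_i:=\p_{U_i}^2f^i(0)>0 .
\]
Here $\la_i=\la_i(0)$ and $f^i$ is the $i$-th component of $f$. Let $\be_i$ be the coordinate vectors, so that $r_i(0)=\be_i/c_i$. Put
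\[
A_j=B_j\eta'',\qquad\beta_i=B_1(0)\be_i\cdot\be_i,\qquad 8\gamma=\min_{\la_i\ne\la_j}|\la_i-\la_j| .
\]
A bar denotes the average in $y$. The constants $c,C>0$ depend only on the system, $U_-$ and $K$. For $U\in K$ and $V$ near $0$ we have $\eta(U|V)\simeq|U-V|^2$. Moreover, each of the functions $H=\eta(U|V)$, $q(U;V)$, $f(U|V)$, $\eta'(U|V)$ satisfies
\begin{equation}\label{quad}
|H|\le C|U-V|^2,\qquad|\nabla_UH|\le C|U-V| .
\end{equation}
In particular, their Taylor expansions in $U-V$ of order two or three hold on all of $K$, with the usual remainders.

\section{Preliminaries}\label{s2}
\subsection{Viscous shock waves}
The next lemma goes back to Majda--Pego \cite{MP}; see also \cite{KMV}. We recall the argument because we need it for every family.

\begin{lemm}\label{shock}
For $i\in\IS$ and small $\de$ there are a profile $\mathbf S_i$ and an increasing bijection $k_i:\R\to(0,1)$, with $k_i(0)=\frac12$, such that
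\[
\mathbf S_i'=-\de_ik_i'(\be_i+O(\de)),\quad k_i'=\frac{c_i\de_i}{2\beta_i}(1+O(\de))k_i(1-k_i),\quad|\mathbf S_i''|\le C\de_i|\mathbf S_i'| .
\]
\end{lemm}
\begin{proof}
The profile solves $A_1(S)S'=f(S)-f(\omega)-\sigma(S-\omega)$ with $(\omega,\sigma)=(\omega_{i-1},\sigma_i)$. At $(S,\omega,\sigma)=(0,0,\la_i)$ the linearization is $B_1(0)^{-1}(f'(0)-\la_i)$. Since $f'(0)$ is symmetric and $B_1(0)$ is positive definite, its only eigenvalue on the imaginary axis is a simple zero, with eigenvector $\be_i$.

For nearby parameters, the center manifold is thus a curve through both end states, with tangent $\be_i+O(\de)$ between them. Parametrize it by $s=S\cdot\be_i$, and let $s_->s_+$ be the values at the end states. The $i$-th component of the equation reads
\[
(\beta_i+O(\de))s'=\tfrac12(c_i+O(\de))(s-s_-)(s-s_+).
\]
Take $k_i=(s_--s)/(s_--s_+)$. The last estimate holds because the derivative of the reduced vector field is $O(\de_i)$ between its zeros.
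\end{proof}
For $i\in\IS$ we set $W_i=\mathbf S_i(x_1-\sigma_it+X_i)$ and $m_i=\de_ik_i'(x_1-\sigma_it+X_i)$.

\subsection{Approximate rarefaction waves}
For $i\in\IR$ we follow \cite{MN}. Let $w_i$ solve $\p_tw+w\p_1w=0$ with initial value
\[
w^0(x_1)=\tfrac12\bigl(\la_i(\omega_i)+\la_i(\omega_{i-1})\bigr)+\tfrac12\bigl(\la_i(\omega_i)-\la_i(\omega_{i-1})\bigr)\tanh(\de_ix_1).
\]
Let $W_i$ be the point of the rarefaction curve at which $\la_i(W_i)=w_i$, and put $m_i=\p_1w_i>0$. Then $\p_tW_i+\p_1f(W_i)=0$ and $\p_1W_i=m_ir_i(W_i)$. Along characteristics $m_i=(w^0)'/(1+t(w^0)')$, so $m_i$ has a single maximum in $x_1$, and
\begin{equation}\label{rar}
\|m_i\|_{L^\infty}+\|\p_1m_i\|_{L^1}\le\frac{C\de_i^2}{1+\de_i^2t},\qquad|\p_1m_i|\le C\de_im_i .
\end{equation}
At distance $s$ from the fan $[\la_i(\omega_{i-1})t,\la_i(\omega_i)t]$, we have $m_i\le C\de_i^2e^{-2\de_is}$. By \cite{MN} and the $L^1$ contraction for Burgers' equation,
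\begin{equation}\label{rar2}
\lim_{t\to\infty}\|W_i-\mathbf R_i(\cdot/t)\|_{L^\infty}=0,\qquad\|W_i-\mathbf R_i(\cdot/t)\|_{L^2}^2\le C\de_i .
\end{equation}

\subsection{The superposition wave, the weight and the shifts}
Sums over $i$ run over $\IS\cup\IR$. For both kinds of waves, $|\p_1W_i|\simeq m_i\le C\de_i^2$ and $\int m_i\,dx_1\le C\de_i$. Define
\[
\tU=\sum_i(W_i-\omega_{i-1}),\qquad\psi=U-\tU,\qquad u=\bar\psi,\qquad m=\sum_im_i .
\]
Then $|\tU|\le C\de$ and
\begin{equation}\label{eqU}
\p_t\tU+\p_1f(\tU)=\p_1(A_1(\tU)\p_1\tU)+\sum_{\IS}\dot X_i\p_1W_i+Z,\qquad|Z|\le C\cR,
\end{equation}
where
\[
\cR=\sum_im_i|\tU-W_i|+\sum_{i\ne j}m_im_j+\sum_{\IR}(m_i^2+|\p_1m_i|).
\]

The weight is
\[
a=\exp\Bigl(\sum_i\La_ib_i\Bigr),\qquad b_i=\int_{-\infty}^{x_1}m_i .
\]
In case (A), every $\La_i$ is zero. In case (B), $\La_i$ is given by $(R_i)$ for a rarefaction. For shocks we take $\La_1=-\La$ and $\La_n=\La$, with a large constant $\La$. The threshold $\de_0$ is always chosen last, so $a=1+O(\La\de)$ is close to $1$.

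For $i\in\IS$ let
\[
\cY_i=\int_\Omega a\bigl(\La_im_i\,\eta(U|\tU)-\eta''(\tU)\psi\cdot\p_1W_i\bigr)dx .
\]
Given a large constant $M$, the shifts solve $X_i(0)=0$ and
\begin{equation}\label{shift}
\dot X_i=\begin{cases}\text{the point of $[-\gamma,\gamma]$ nearest to }-M\cY_i/\de_i&\text{in case (A)},\\-M\cY_i/\de_i&\text{in case (B)}.\end{cases}
\end{equation}
The right side is continuous in $t$ and locally Lipschitz in the shifts. It is bounded on bounded time intervals, uniformly in the shifts. So \eqref{shift} has a unique global $C^1$ solution. In both cases $-\dot X_i\cY_i\ge\de_i|\dot X_i|^2/M$.

Finally, set
\begin{gather*}
E=\|\psi\|_{L^2}^2,\qquad D=\|\nabla\psi\|_{L^2}^2,\qquad h=\sup_{x_1}\|\psi(t,x_1,\cdot)\|_{L^2_y},\\
G_i=\int_\Omega m_i|\psi|^2dx,\qquad\Sigma=D+\sum_iG_i+\sum_{\IS}\de_i|\dot X_i|^2 .
\end{gather*}
We have $E(0)\le2E_0+C\de$. The Sobolev inequality in $x_1$ and the Poincar\'e inequality in $y$ give
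\begin{equation}\label{sob}
\|u\|_{L^\infty}^4\le h^4\le ED,\qquad\|u\|_{L^6}^6\le E^2D,\qquad\|\psi-u\|_{L^2}^2\le CD .
\end{equation}
Since $K$ is convex, $\bar U=\tU+u$ lies in $K$. For $H$ as in \eqref{quad} with $V=\tU$, it follows that
\begin{equation}\label{avg}
\int m_i|H(U)-H(\bar U)|\le C\de_i(G_iD)^{1/2},\qquad0\le G_i-\int m_i|u|^2\le C\de_i^2D .
\end{equation}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{s3}
\subsection{Local estimates and a priori estimates}
We extend solutions periodically to $\R^d$ and write $\cQ_s=(t-s^2,t]\times\{x':|x'-x|<s\}$. The first proposition is of a classical type and is proved in the appendix.

\begin{prop}\label{local}
\textup{1)} A uniform system has a global weak solution whenever $E_0<\infty$.

\textup{2)} Let $K$ be admissible. There is $\ep_1>0$ such that the following holds for $0<s\le1$. Suppose that the mean of $|U|^2$ over $\cQ_s$, for a $K$-valued weak solution, is at most $\varepsilon^2\le\ep_1^2$. Then $U$ is smooth in $\cQ_{s/2}$, and $|\p_t^l\nabla^kU|\le C_{k,l}\,\varepsilon s^{-k-2l}$ there for all $k,l\ge0$.

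\textup{3)} If $\ep_0$ is small, two weak solutions with the same data and bounded by $\ep_0$ coincide, provided that one of them satisfies $|\nabla U|\le\ep_0(1+t^{-1/2})$.
\end{prop}

\begin{prop}\label{L2}
Under the assumptions of Theorem \ref{thm2}, the constants $M,\La,\de_0$ can be chosen so that
\[
\sup_{t\ge0}E+\int_0^\infty\Bigl(D+\sum_{\IS}\de_i|\dot X_i|^2\Bigr)dt\le C(E_0+\de).
\]
In case (A) we also have $\int_0^\infty\Sigma\,dt\le C(E_0+\de)$.
\end{prop}

\begin{prop}\label{amp}
Let the system be uniform and let $\ep_0>0$. If $C_0$ is large enough and \eqref{osc} holds, then every global weak solution is smooth for $t>0$, with $|U|\le\ep_0$ and $|\nabla U|\le\ep_0(1+t^{-1/2})$.
\end{prop}

\subsection{Time-asymptotic behavior}
We prove Theorem \ref{thm2}. Existence is Proposition \ref{local}, and \eqref{stab} follows from Proposition \ref{L2} and \eqref{rar2}.

By \eqref{sob}, $h\in L^4(0,\infty)$, so $\int_{t-1}^th^2\to0$. The mean of $|U|^2$ over any cylinder $\cQ_1$ ending at time $t$ is at most $C\de^2+C\int_{t-1}^th^2$. This is below $\ep_1^2$ for large $t$ if $\de_0$ is small. Hence $U$ is eventually smooth, with bounded derivatives. Since $\dot X_i\in L^2$, the function $\psi$ is then uniformly continuous in $(t,x)$. Its $L^2$ norm on unit cylinders tends to zero uniformly in $x$, so $\|\psi(t)\|_{L^\infty}\to0$. It follows that $\cY_i\to0$. Now \eqref{rar2} and \eqref{shift} give \eqref{conv}.

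\subsection{Global existence}
We prove Theorem \ref{thm1}. Near $0$, use the variable $V=\eta'(U)$ and the potentials $\Psi_0=V\cdot U-\eta$ and $\Psi_j=V\cdot f_j-q_j$. Then $U=\nabla_V\Psi_0$ and $f_j=\nabla_V\Psi_j$. Let $\Psi_j^{(2)}$ be the second order Taylor polynomial of $\Psi_j$ at $0$. Let $\chi\in C_c^\infty(\R^n;[0,1])$ equal $1$ near $0$. Replace $\Psi_j$ (for $0\le j\le d$) and $B_j$ by
\[
\Psi_j^{(2)}+\chi(V/s)(\Psi_j-\Psi_j^{(2)}),\qquad B_j(0)+\chi(V/s)(B_j-B_j(0)).
\]
For small $s$ the new $\Psi_0$ has Hessian $I+O(s)$. The new potentials therefore define a uniform system, whose entropy is the Legendre transform of the new $\Psi_0$. It agrees with \eqref{sys} for $|U|\le\ep_0$, if $\ep_0$ is small.

The new system has a global weak solution by Proposition \ref{local}. By Proposition \ref{amp}, this solution is smooth and solves \eqref{sys}. It is unique by Proposition \ref{local}. Since $\de\le\|U_0\|_{L^\infty}$, condition \eqref{osc} implies (A) when $C_0$ is large. Theorem \ref{thm2} finishes the proof.

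\section{Energy estimate}\label{s4}
This section proves Proposition \ref{L2}.

\subsection{Wave interaction estimates}
The waves stay apart provided that
\begin{equation}\label{sep}
\dot X_i\ge-\gamma\quad\text{if }i<n,\qquad\dot X_i\le\gamma\quad\text{if }i>1 .
\end{equation}
This is clear in case (A). In case (B) it is part of Lemma \ref{layerB}, whose proof does not use it.

\begin{lemm}\label{inter}
Assume \eqref{sep}, and let $\rho(t)=\|\cR\|_{L^1(\R)}+\|\cR\|_{L^\infty(\R)}$. Then $\int_0^\infty\rho^{4/3}dt\le C\de^{2/3}$ and $\int_0^\infty\rho^2dt\le C\de^2$.
\end{lemm}
\begin{proof}
Let $i<j$. By \eqref{sep}, the center or fan of the $i$-wave lies to the left of $x_1=(\la_i+\la_j)t/2$, and that of the $j$-wave lies to the right. Both are at distance at least $\gamma t$ from this point. To its right, $|W_i-\omega_i|$, $m_i$ and the integral of $m_i$ are at most $C\de_ie^{-c\de_it}$. The symmetric statement holds for $j$ on the left. We also have
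\[
\tU-W_i=\sum_{j<i}(W_j-\omega_j)+\sum_{j>i}(W_j-\omega_{j-1}).
\]
Together with \eqref{rar}, this gives
\[
\rho\le C\sum_{i\ne j}\de_i\de_je^{-c\de_it}+C\sum_{\IR}\frac{\de_i^2}{1+\de_i^2t}.
\]
Integration gives both bounds.
\end{proof}

The interactions within the perturbation are measured by the following potential.

\begin{lemm}\label{glimm}
Let $e_j\ge0$ satisfy $\p_te_j+\p_1(\la_je_j+\Phi_j)=s_j$ on $\R$, for $1\le j\le n$. Put
\[
\cF=\sum_j\int e_j,\qquad P=\sum_{j<k}\int e_je_k,\qquad Q=\sum_{j<k}\iint_{x_1>x_1'}e_j(x_1)e_k(x_1').
\]
Then $0\le Q\le\cF^2$ and
\[
\dot Q+8\gamma P\le\sum_{j\ne k}\int|\Phi_j|e_k+\cF\sum_j\|s_j\|_{L^1}.
\]
\end{lemm}
\begin{proof}
The fluxes contribute $\int[(\la_je_j+\Phi_j)e_k-e_j(\la_ke_k+\Phi_k)]$ to the derivative of the $(j,k)$ term. The sources contribute at most $\|s_j\|_{L^1}\|e_k\|_{L^1}+\|e_j\|_{L^1}\|s_k\|_{L^1}$.
\end{proof}
In our applications, $e_j\in C_tL^1\cap L^4_tL^2$, $\Phi_j\in L^{4/3}_tL^2$ and $s_j\in L^1_tL^1$ locally in time. The computation is then justified by mollification.

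\subsection{Relative entropy method}
Let $\mathbf B_j$ be the symmetric part of $\eta''B_j\eta''$, and put
\[
\bD=\sum_j\int_\Omega\mathbf B_j(U)\p_j\psi\cdot\p_j\psi\,dx\simeq D .
\]
Write $\eta_*=\eta(U|\tU)$ and $q_*=q(U;\tU)$. The hyperbolic terms are
\begin{align*}
\cH_i&=\int a\bigl[\La_im_i(q_*-\sigma_i\eta_*)-\eta''(\tU)\p_1W_i\cdot f(U|\tU)\bigr]dx,&&i\in\IS,\\
\cH_i&=\int am_i\bigl[\La_i(q_*-\la_i(\tU)\eta_*)-\eta''(\tU)r_i(\tU)\cdot f(U|\tU)\bigr]dx,&&i\in\IR .
\end{align*}

\begin{lemm}\label{rel}
Assume \eqref{sep}, and fix $\tau>0$ and the $\La_i$. There is $C_\tau$, depending also on the $\La_i$, such that for small $\de$
\[
\frac d{dt}\int a\eta_*\le\sum_{\IS}(\dot X_i\cY_i+\tau G_i)+\sum_i\cH_i-(1-\tau)\bD+C_\tau(\rho^2E+\rho^{4/3}E^{1/3}).
\]
\end{lemm}
\begin{proof}
Let $v=\eta'(U)-\eta'(\tU)$. Locally in time, $v\in L^2_tH^1$ and $\p_tU\in L^2_tH^{-1}$. So the chain rule $\p_t\eta_*=v\cdot\p_tU-\eta''(\tU)\psi\cdot\p_t\tU$ is valid. By \eqref{sys} and \eqref{eqU},
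\begin{align*}
\frac d{dt}\int a\eta_*={}&\int\bigl(\p_ta\,\eta_*+\p_1a\,q_*-a\,\eta''(\tU)\p_1\tU\cdot f(U|\tU)\bigr)\\
&-\int a\,\eta''(\tU)\psi\cdot\Bigl(\sum_{\IS}\dot X_i\p_1W_i+Z\Bigr)\\
&-\sum_j\int\p_j(av)\cdot\bigl(A_j(U)\p_jU-A_j(\tU)\p_j\tU\bigr)\\
&+\int a\,\eta'(U|\tU)\cdot\p_1(A_1(\tU)\p_1\tU).
\end{align*}
In the rest of this proof, constants may depend on the $\La_i$. We have $\p_tb_i=(\dot X_i-\sigma_i)m_i$ for a shock, and $\p_tb_i=-\la_i(W_i)m_i$ for a rarefaction. Hence the first two lines equal
\[
\sum_{\IS}\dot X_i\cY_i+\sum_i\cH_i+O\Bigl(\int\cR(|\psi|+|\psi|^2)\Bigr).
\]
In the third line, the two factors are $a\eta''(U)\p_j\psi+O(m|\psi|)$ and $A_j(U)\p_j\psi+O(m|\psi|)$. Moreover, $m^2+|\p_1^2\tU|\le C\de\sum_{\IS}m_i+C\cR$. So the last two lines are at most
\[
-(1-\tfrac\tau2)\bD+C_\tau\de\sum_{\IS}G_i+C_\tau\int\cR|\psi|^2 .
\]
Finally, $\int\cR(|\psi|+|\psi|^2)\le\rho((ED)^{1/4}+(ED)^{1/2})$ by \eqref{sob}. Young's inequality concludes the proof.
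\end{proof}

\subsection{Poincar\'e type inequalities}
For functions on $(0,1)$, write $\|\cdot\|_p$ for the $L^p$ norm and $[\phi]^2=\int_0^1z(1-z)|\phi'|^2dz$. We use two results of Kang--Vasseur \cite[Lemma 2.9 and Proposition 3.3]{KV}.

\begin{lemm}\label{KV}
Let $\phi\in L^2(0,1)$ with $[\phi]<\infty$. Then
\begin{equation}\label{lin}
\int\phi^2\le\Bigl(\int\phi\Bigr)^2+\frac12[\phi]^2 .
\end{equation}
For each $C_1>0$ there is $\kappa\in(0,1)$ such that, whenever $\int\phi^2\le C_1$,
\begin{equation}\label{nonlin}
(1+\kappa)\int\phi^2+\frac23\int\phi^3\le\frac1\kappa\Bigl(\int(\phi^2+2\phi)\Bigr)^2+(1-\kappa)[\phi]^2 .
\end{equation}
\end{lemm}
Under $z=\sin^2(\vartheta/2)$, the quantity $[\phi]^2$ is the normalized Dirichlet integral of a zonal function on the two-sphere. Ladyzhenskaya's inequality on the sphere therefore gives
\begin{equation}\label{lady}
\|\phi\|_4^2\le C\|\phi\|_2(\|\phi\|_2+[\phi]),\qquad\|\phi\|_3^3\le C\|\phi\|_2^2(\|\phi\|_2+[\phi]).
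\end{equation}

Fix $t$ and $i\in\IS$. We regard functions of $x_1$ as functions of $z=k_i(x_1-\sigma_it+X_i)$. Then $m_i\,dx_1=\de_i\,dz$, and $\de_i[u]^2\le CD$ by Lemma \ref{shock}. Put $u^\perp=u-u_i\be_i$.

Several shocks have to share one dissipation, so each will mainly use the part near its center. For $0<\theta<\frac14$, call $\{\theta\le z\le1-\theta\}$ the \emph{core} of the shock. Let $\bD_i$ be the part of the integral $\bD$ over the core. Let
\[
\mu=\beta_i^{-1}\mathbf B_1(0)\be_i\cdot u=u_i+O(|u^\perp|).
\]
Let $\mu^\theta$ be the continuous function equal to $\mu$ on the core and constant on each side of it.

\begin{lemm}\label{core}
With $C$ independent of $\theta$, we have $\de_i\|\mu^\theta-\mu\|_2^2\le C\theta D$. If $\|\psi\|_{L^2_y}\le\zeta$ on the core, then
\[
\tfrac12c_i\de_i[\mu^\theta]^2\le\bD_i+C(\zeta+\de)D .
\]
\end{lemm}
\begin{proof}
For $z<\theta$, the Cauchy--Schwarz inequality gives $|\mu(z)-\mu(\theta)|^2\le C[\mu]^2\log(\theta/z)$. The other side is symmetric, and the first bound follows.

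For the second, put $s=\p_1\mu$. Since $\mathbf B_1=\mathbf B_1(U)$ is positive definite,
\[
\mathbf B_1\p_1\psi\cdot\p_1\psi\ge2s\,\mathbf B_1\be_i\cdot\p_1\psi-s^2\,\mathbf B_1\be_i\cdot\be_i .
\]
On the core, $\|\mathbf B_1(U)-\mathbf B_1(0)\|_{L^2_y}\le C(\zeta+\de)$. So the $y$-average of the right side is at least $\beta_is^2-C(\zeta+\de)\|\p_1\psi\|_{L^2_y}^2$. Integrate over the core and use the formula for $k_i'$.
\end{proof}

The next lemma holds for perturbations of any size.

\begin{lemm}\label{layerB}
In case (B) there are $\kappa,M,\theta,\La,c>0$ such that, for small $\de$, \eqref{sep} holds and each $i\in\IS$ satisfies
\[
\cH_i+cG_i\le\frac M{2\de_i}\cY_i^2+(1-\kappa)\bD_i+\frac\kappa4\bD .
\]
\end{lemm}
\begin{proof}
Assume $\de\le\La^{-3}$, and rescale by
\begin{gather*}
g=\La_iu,\qquad N^2=\La^2G_i/\de_i,\qquad N_\perp=\|g^\perp\|_2,\qquad\hat\cY=2\La_i\cY_i/\de_i,\\
(\hat\cH,\hat D,\hat D_i)=\frac{2\La^2}{c_i\de_i}(\cH_i,\bD,\bD_i).
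\end{gather*}
Then $[g]^2\le C\hat D$, and $0\le N^2-\|g\|_2^2\le C\de^2\hat D$ by \eqref{avg}. It suffices to prove
\begin{equation}\label{goal}
\hat\cH+\frac\kappa2N^2\le\frac M{4c_i}\hat\cY^2+(1-\kappa)\hat D_i+\frac\kappa4\hat D .
\end{equation}

\noindent\textbf{Expansions.} By \eqref{quad} and \eqref{avg}, replacing $a$ by $1$ and $U$ by $\bar U$ changes $\hat\cH$ by at most $C\La^{-1}(N^2+\hat D)$. Taylor's formula gives
\begin{gather*}
q(\bar U;\tU)-\sigma_i\eta(\bar U|\tU)=\tfrac12\sum_j(\la_j-\la_i)u_j^2+O(\de|u|^2)+T_3,\\
|T_3|\le C|u|^3,\qquad|T_3-\tfrac13c_iu_i^3|\le C(\de|u|^3+|u|^2|u^\perp|+|u|^4).
\end{gather*}
The coefficient $c_i/3$ comes from
\[
\frac d{ds}\bigl(q(s\be_i;0)-\la_i\eta(s\be_i|0)\bigr)=\eta'(s\be_i)\cdot(f'(s\be_i)-\la_i)\be_i=c_is^2+O(s^3).
\]
Also,
\begin{equation}\label{fexp}
-\eta''(\tU)\p_1W_i\cdot f(\bar U|\tU)=m_i\bigl(\tfrac12c_iu_i^2+O(\de|u|^2+|u||u^\perp|+|u|^3)\bigr).
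\end{equation}
Since $i$ is extremal, $\La_i(\la_j-\la_i)\le-c\La$ for $j\ne i$. We obtain a rough bound and a precise one:
\begin{align}
\hat\cH&\le CN^2+C\|g\|_3^3+C\La^{-1}\hat D,\label{rough}\\
\hat\cH&\le\int(g_i^2+\tfrac23g_i^3)-c\La N_\perp^2+CN_\perp(N+\|g\|_4^2)+\frac C\La(N^2+\hat D+\|g\|_4^4).\label{fine}
\end{align}
In the same way, from $\eta_*\simeq|\psi|^2$ and $\eta(\bar U|\tU)=\frac12|u|^2+O(\de|u|^2+|u|^3)$,
\begin{equation}\label{Yexp}
\hat\cY\ge cN^2-CN,\qquad\Bigl|\hat\cY-\int(|g|^2+2g_i)\Bigr|\le\frac C\La(N+N^2+\hat D+\|g\|_3^3).
\end{equation}
None of these constants depends on $\La$.

Fix $N_0\ge1$ such that $N\ge N_0$ implies $\hat\cY\ge cN^2/2$. Fix $C_1$ such that $N\le N_0$ implies $(\|\La\mu\|_2+1)^2\le C_1$. Take $\kappa$ from Lemma \ref{KV}. From now on, constants may depend on $\kappa$, but not on $M,\theta,\La$ unless this is indicated.

\smallskip
\noindent\textbf{Large size or large dissipation.} By \eqref{rough} and \eqref{lady}, for large $\La$,
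\[
\hat\cH+N^2\le C_2(N^2+N^4)+\frac\kappa8\hat D .
\]
If $N\ge N_0$, this gives \eqref{goal} once $M$ is large. We fix such an $M$, with $M\ge8c_i/\kappa$. If $N\le N_0$ and $\kappa\hat D\ge8C_2(1+N_0^2)N^2$, it gives \eqref{goal} as well.

\smallskip
\noindent\textbf{The remaining case.} Now $N\le N_0$ and $\hat D\le CN^2$. Put $\phi=\La_i\mu^\theta$. By Lemma \ref{core}, $\|\phi-\La_i\mu\|_2\le C\sqrt\theta N$. For small $\theta$ we get $\int\phi^2\le C_1$ and, with \eqref{lady},
\[
\|\phi-g_i\|_2\le C(\sqrt\theta N+N_\perp),\qquad\|g\|_4+\|\phi\|_4\le CN .
\]
Set $\Delta=N_\perp+(\sqrt\theta+\La^{-1})N$, so that $\Delta\le3N$. Then \eqref{fine} and \eqref{Yexp} yield
\begin{gather*}
\hat\cH\le\int(\phi^2+\tfrac23\phi^3)-c\La N_\perp^2+CN\Delta,\\
N^2\le\int\phi^2+CN\Delta,\qquad\Bigl|\hat\cY-\int(\phi^2+2\phi)\Bigr|\le C\Delta .
\end{gather*}
The Sobolev inequality on $[\theta,1-\theta]$ gives $\La^2\|\psi\|^2_{L^2_y}\le C_\theta(N^2+\hat D)\le C_\theta$ on the core. Lemma \ref{core} then gives $[\phi]^2\le\hat D_i+C_\theta\La^{-1}N^2$. We apply \eqref{nonlin} and find
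\[
\hat\cH+\kappa N^2\le\frac2\kappa\hat\cY^2+(1-\kappa)\hat D_i-c\La N_\perp^2+CN\Delta+C_\theta\La^{-1}N^2 .
\]
By Young's inequality, the last three terms add up to at most $(C\sqrt\theta+C_\theta\La^{-1})N^2$. Choosing first $\theta$ and then $\La$, we obtain \eqref{goal}.

\smallskip
\noindent\textbf{Separation.} We have $\dot X_i=-M\hat\cY/(2\La_i)$, and $\hat\cY\ge-C$ by \eqref{Yexp}. Thus $\dot X_1\ge-CM/\La$ and $\dot X_n\le CM/\La$. As $M$ was fixed before $\La$, this gives \eqref{sep}.
\end{proof}

In case (A) there is no weight, and the transversal components leave the remainder
\[
G^\perp=\sum_i\sum_{j\ne i}\int_\R m_iu_j^2\,dx_1 ,
\]
where $j$ runs over all families other than $i$.

\begin{lemm}\label{layerA}
In case (A) there are $M,\theta,c>0$ such that, for small $\de$,
\begin{align*}
\cH_i+cG_i&\le CG^\perp+C\de(1+E)D,&&i\in\IR,\\
\cH_i+cG_i+\tfrac12\dot X_i\cY_i&\le\tfrac34\bD_i+\tfrac1{8n}\bD+CG^\perp+C\de(1+E)D,&&i\in\IS .
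\end{align*}
\end{lemm}
\begin{proof}
Let $\zeta>0$ be a small constant, fixed below. If $h\ge\zeta$, then
\[
|\cH_i|+G_i\le C\de h^2\le C\zeta^{-2}\de ED
\]
by \eqref{sob}. Since $\dot X_i\cY_i\le0$, both claims follow.

Suppose $h\le\zeta$, and put $I_i=\int m_iu_i^2$. By \eqref{avg}, $G_i\le I_i+G^\perp+C\de^2D$. By \eqref{avg}, \eqref{fexp} and its analogue for rarefactions, $\cH_i$ equals $\frac12c_iI_i$ for a shock and $-\frac12I_i$ for a rarefaction, up to an error of at most
\[
C(\zeta+\de)G_i+C(G_iG^\perp)^{1/2}+C\de D .
\]
This proves the claim for rarefactions. For shocks it gives, for some $c>0$,
\[
\cH_i+2cG_i\le\tfrac58c_iI_i+CG^\perp+C\de D .
\]
We have $\de_i\|\mu^\theta-u_i\|_2^2\le C\theta D+CG^\perp$ and $\cY_i/\de_i=\int_0^1u_i\,dz+O(\de\|u\|_2)$. Using $\|u_i\|_2^2\le\frac65\|\mu^\theta\|_2^2+6\|\mu^\theta-u_i\|_2^2$, then \eqref{lin}, then Lemma \ref{core}, we get
\[
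\tfrac58c_iI_i\le\tfrac34\bD_i+C_3\cY_i^2/\de_i+C(\theta+\zeta+\de)D+CG^\perp+C\de G_i .
\]
The constants do not depend on $M,\theta,\zeta$. Take $M=2C_3$. Since $|\cY_i|\le C\de_i\zeta$, the truncation in \eqref{shift} is inactive for small $\zeta$, and then $\frac12\dot X_i\cY_i=-C_3\cY_i^2/\de_i$. It remains to take $\theta$ and $\zeta$ small.
\end{proof}

\subsection{Transversal estimates}
For $T>0$ let
\[
\cN=\cN(T)=\de+\sup_{[0,T]}E+\int_0^T\Sigma\,dt .
\]

\begin{lemm}\label{trans}
In case (A), if $\de$ is small and $\de(1+\cN)\le1$, then
\[
\int_0^TG^\perp dt\le C\de(1+\cN)\cN .
\]
\end{lemm}
\begin{proof}
Subtract \eqref{eqU} from \eqref{sys} and average in $y$:
\[
\p_tu+\p_1\bigl(f'(\tU)u+\tfrac12f''(\tU)(u,u)+\Gamma\bigr)=-\sum_{\IS}\dot X_i\p_1W_i-Z .
\]
Here $\Gamma$ collects the viscous flux, the difference $\overline{f(U)}-f(\bar U)$, and the Taylor remainder $O(|u|^3)$. By \eqref{sob}, $\|\Gamma\|_{L^2}\le C(1+E)\Sigma^{1/2}$.

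Let $l_j(U)$ be smooth left eigenvectors with $l_j(0)=\be_j$, and put $v_j=l_j(\tU)\cdot u$. Then $|v-u|\le C\de|u|$ and $\|\p_1v\|_{L^2}^2\le C\Sigma$. Since $|\dot X_i|\le\gamma$, we have $|\p_t\tU|\le Cm$. Hence, with smooth coefficients $d_{jkl}$,
\begin{multline*}
\p_tv_j+\la_j(\tU)\p_1v_j+\p_1\Bigl(\sum_{k,l}d_{jkl}(\tU)v_kv_l+l_j\cdot\Gamma\Bigr)\\
=O\Bigl(m(|u|+|u|^2+|\Gamma|)+\sum_{\IS}|\dot X_i|m_i+\cR\Bigr).
\end{multline*}
Multiply by $2v_j$ and move the derivative onto $v_j$. This produces the terms $v_kv_l\p_1v_j$. For $k=l$ we write
\[
v_j^2\p_1v_j=\tfrac13\p_1v_j^3,\qquad v_k^2\p_1v_j=\p_1(v_jv_k^2)-2v_jv_k\p_1v_k\quad(k\ne j).
\]
Thus $e_j=v_j^2$ satisfies the balance law of Lemma \ref{glimm}, with
\begin{align*}
|\Phi_j|&\le C|v_j|(\de|v_j|+|u|^2+|\Gamma|),\\
|s_j|&\le C|\p_1v|\Bigl(\sum_{k<l}|v_kv_l|+|\Gamma|\Bigr)+C|u|\Bigl(m(|u|+|u|^2+|\Gamma|)+\sum_{\IS}|\dot X_i|m_i+\cR\Bigr).
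\end{align*}
Let $\Pi=\int_0^TP\,dt$, which is finite. We have $\int m|u|^4\le C\de ED$ and $\int|u|\cR\le D+\rho^{4/3}E^{1/3}$. With Lemma \ref{inter} and $\de\le\cN$, we get
\[
\int_0^T\|s_j\|_{L^1}dt\le C(\Pi\cN)^{1/2}+C(1+\cN)\cN .
\]
For $k\ne j$ we have $|\Phi_j|e_k\le C\de e_je_k+C|u|^3(|v_jv_k|+|\Gamma|)$. Lemma \ref{glimm} and \eqref{sob} now give
\[
\Pi\le C\de\Pi+C\Pi^{1/2}\cN^{3/2}+C(1+\cN)\cN^2 .
\]
Therefore $\Pi\le C(1+\cN)\cN^2$, with no smallness of $\cN$. Consequently
\begin{equation}\label{src}
\int_0^T\|s_j\|_{L^1}dt\le C(1+\cN)\cN .
\end{equation}

Now let $j\ne i$, and test the balance law with $b_i$, where $0\le b_i\le C\de$:
\[
\int(\p_tb_i+\la_jm_i)v_j^2=\frac d{dt}\int b_iv_j^2-\int m_i\Phi_j-\int b_is_j .
\]
Since $|\p_tb_i+\la_im_i|\le2\gamma m_i$, the factor $\p_tb_i+\la_jm_i$ has a fixed sign and modulus at least $6\gamma m_i$. Moreover,
\[
\int m_i|\Phi_j|\le\gamma\int m_iv_j^2+C\de ED+C\de^2(1+E)^2\Sigma .
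\]
Integrate in time, and use \eqref{src}, $\de(1+\cN)\le1$ and $|v-u|\le C\de|u|$.
\end{proof}

\subsection{$L^2$ estimates}
Fix the constants as in Lemma \ref{layerA} or Lemma \ref{layerB}. The core of the $i$-shock has length at most $C/\de_i$. So there is $T_i\le C/\de_i$ such that this length is at most $\gamma t$ for $t\ge T_i$. By \eqref{sep}, the shocks with $T_i\le t$ have disjoint cores at time $t$. For these shocks, $\sum\bD_i\le\bD$.

For $t<T_i$ we use instead $|\cH_i|+G_i\le C\de_i^2E$. All errors are collected in
\[
\mathcal E=\rho^2E+\rho^{4/3}E^{1/3}+\sum_{\IS}\mathbf 1_{\{t<T_i\}}\de_i^2E .
\]
With $E_T=\sup_{[0,T]}E$, Lemma \ref{inter} gives
\begin{equation}\label{err}
\int_0^T\mathcal E\,dt\le C\de E_T+C\de^{2/3}E_T^{1/3}.
\end{equation}

In case (B), $(R_i)$ gives $\cH_i\le0$ for $i\in\IR$. Lemma \ref{rel} with small $\tau$, and Lemma \ref{layerB}, yield
\[
\frac d{dt}\int a\eta_*+cD+c\sum_{\IS}\de_i|\dot X_i|^2\le C\mathcal E .
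\]
Integration, \eqref{err} and Young's inequality prove Proposition \ref{L2} in this case.

In case (A), Lemmas \ref{rel} and \ref{layerA} yield
\[
\frac d{dt}\int\eta_*+c\Sigma\le CG^\perp+C\de(1+E)D+C\mathcal E .
\]
By \eqref{err} and Lemma \ref{trans}, as long as $\de(1+\cN)\le1$,
\[
\cN\le C_4(E_0+\de)+C_4\de(1+\cN)\cN .
\]
The function $\cN(T)$ is continuous, and we may assume $\cN(0)\le C_4(E_0+\de)$. If $\de(1+E_0)$ is small, it follows that $\cN(T)\le2C_4(E_0+\de)$ for all $T$. This proves Proposition \ref{L2}.

\section{Proof of Proposition \ref{amp}}\label{s5}
Let $\ep$ be the right side of \eqref{osc}. Then $\de\le C\ep$, so case (A) of Proposition \ref{L2} applies when $C_0$ is large. In this section $\cN=C(1+E_0)\ge1$ denotes the resulting bound for $\sup E+\int_0^\infty\Sigma\,dt$. The constants $C$ remain independent of $E_0$.

\subsection{Reduction to the planar mode}
Let $\chi>0$ be an exponentially decaying weight with $|\nabla\chi|\le\chi/L$. Testing \eqref{sys} with $\chi\eta'(U)$ gives
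\begin{equation}\label{uloc}
\frac d{dt}\int\chi\,\eta(U|0)\le C(L^{-1}+L^{-2})\int\chi\,\eta(U|0).
\end{equation}
For $0<t\le1$, apply this on $[0,t]\times\R^d$ with $\chi=e^{-|x-x'|/L}$ and $L=\sqrt t$. Proposition \ref{local} shows that $U$ is smooth, with $|U|+\sqrt t\,|\nabla U|\le C\ep$.

Next consider the continuous function
\[
\mathcal A(t)=\sup_{x_1'}\|U(t)\|_{L^2((x_1'-1,x_1'+1)\times\T)} .
\]
Apply \eqref{uloc} on $\Omega$ with $\chi=e^{-\ep|x_1-x_1'|}$. It gives $\mathcal A\le C\sqrt\ep$ on $[0,1/\ep]$.

Fix a small constant $\ep_2$, independent of $E_0$. By Proposition \ref{local}, it suffices to show that $\mathcal A<\ep_2$ at all times. Suppose not, and let $T>1/\ep$ be the first time with $\mathcal A(T)=\ep_2$. On $[1,T]$, the function $U$ and each of its derivatives are $O(\ep_2)$. Interior $L^2$ estimates for the differentiated system show that $\nabla U$ is bounded in every $H^k$ on $[2,T]$, which justifies the computations below. Choose $t_0\in[2,1/\ep]$ with
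\begin{equation}\label{t0}
D(t_0)\le2\ep\cN .
\end{equation}
Proposition \ref{local} also gives $\|u(t_0)\|_{L^\infty}\le C\sqrt\ep$.

\begin{lemm}\label{planar}
On $[t_0,T]$ we have $\|\nabla_yU\|_{L^2}^2\le C\ep\cN$. Writing $x$ for $x_1$ and $A=A_1(\bar U)$, we also have
\begin{equation}\label{1d}
u_t+f(u)_x=(Au_x)_x+F,\qquad\int_{t_0}^T\|F\|_{L^2}^2dt\le C\ep\cN .
\end{equation}
\end{lemm}
\begin{proof}
Let $\pi=\p_lU$ with $l\ge2$. Differentiate \eqref{sys} and test with $\pi$. The matrices $f_j'(0)$ are symmetric, so
\[
\frac d{dt}\|\pi\|_{L^2}^2+c\|\nabla\pi\|_{L^2}^2\le C\ep_2\|\pi\|_{L^2}\|\nabla\pi\|_{L^2}.
\]
Since $\bar\pi=0$, the Poincar\'e inequality absorbs the right side. By \eqref{t0},
\[
\sup_{[t_0,T]}\|\pi\|_{L^2}^2+\int_{t_0}^T\|\pi\|_{H^1}^2dt\le C\ep\cN .
\]
The equation in \eqref{1d} holds with
\begin{align*}
F={}&\bigl[f(\bar U)-\overline{f(U)}+\overline{(A_1(U)-A)U_x}\bigr]_x-\bigl[f(\tU+u)-f(\tU)-f(u)\bigr]_x\\
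&+\bigl[(A-A_1(\tU))\tU_x\bigr]_x-\sum_{\IS}\dot X_i\p_xW_i-Z .
\end{align*}
As $U$ is bounded in $C^2$, the first term is at most $C$ times the $y$-average of $|U-\bar U|+|(U-\bar U)_x|$. The next two are $O(m|u|+\de|u_x|)$. Hence
\[
\|F\|_{L^2}^2\le C\bigl(\|\nabla_yU\|_{H^1}^2+\de^2\Sigma+\rho^2\bigr),
\]
and the bound follows from Lemma \ref{inter}.
\end{proof}

\subsection{$L^4\cap\dot H^1$ estimates}
\begin{lemm}\label{L4}
If $C_0$ is large, then $\|u\|_{L^4}^4+\|u_x\|_{L^2}^2\le Ce^{C\cN^2}\sqrt\ep$ on $[t_0,T]$.
\end{lemm}
\begin{proof}
We have $|u|+|A-B_1(0)|\le C\ep_2$ and $|A_x|\le C(|u_x|+\de)$. Define
\begin{gather*}
\xi_j=u_j^2+|u_{j,x}|,\qquad p=\sum_{j<k}\xi_j\xi_k,\qquad\cD=\int\Bigl(\sum_ju_j^2u_{j,x}^2+|u_{xx}|^2\Bigr),\\
J=\int\bigl(p|u_x|+|u|^5|u_x|+|u|^3|F|+|F|^2+\de^2|u_x|^2\bigr).
\end{gather*}

\noindent\textbf{Quartic densities.} Write the quadratic part of $f^j$ at $0$ as
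\[
\tfrac12c_ju_j^2+\sum_{k\ne j}c_{jk}u_ju_k+\mathsf q_j ,
\]
where $\mathsf q_j$ does not involve $u_j$. In the equation for $u_j^4$, the middle sum produces terms $u_j^4u_{k,x}$, which $J$ does not control. We remove them by setting
\[
\Theta_j(u)=u_j^4\Bigl(1+\sum_{k\ne j}\frac{3c_{jk}}{\la_j-\la_k}u_k\Bigr)\simeq u_j^4 .
\]
Indeed, $4u_j^3(u_ju_k)_x-3u_j^4u_{k,x}=(u_j^4u_k)_x$, and so
\begin{multline*}
\nabla\Theta_j\cdot(f'(u)-\la_j)u_x=\Bigl(\tfrac45c_ju_j^5+\sum_{k\ne j}c_{jk}u_j^4u_k+4u_j^3\mathsf q_j\Bigr)_x\\-12u_j^2\mathsf q_ju_{j,x}+O(|u|^5|u_x|).
\end{multline*}
Here $u_j^2|\mathsf q_j|\le Cp$.

The viscous contribution is $(\nabla\Theta_j\cdot Au_x)_x-\nabla^2\Theta_j\,u_x\cdot Au_x$. The expression $\nabla^2\Theta_j\,u_x\cdot Au_x$ is $u_j^2$ times a quadratic form in $u_x$ with bounded coefficients. The coefficient of $u_{j,x}^2$ is $12\beta_j+O(\ep_2)$. Every other monomial contains some $u_{k,x}$ with $k\ne j$, and $u_j^2|u_{k,x}|\le p$. Therefore
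\begin{gather*}
\p_t\Theta_j+(\la_j\Theta_j+\Phi_j^0)_x=-(12\beta_j+O(\ep_2))u_j^2u_{j,x}^2+s_j^0,\\
|\Phi_j^0|\le C|u_j|^3(|u|^2+|u_x|)\le C\xi_j^{3/2}|\xi|,\qquad\|s_j^0\|_{L^1}\le CJ .
\end{gather*}

\noindent\textbf{Gradient densities.} Put $\Xi=u_t+f'(0)u_x$. Then
\[
\p_t(u_{j,x}^2)+(\la_ju_{j,x}^2-2u_{j,x}\Xi_j)_x=-2u_{j,xx}\Xi_j .
\]
By \eqref{1d}, $\Xi-Au_{xx}=A_xu_x-(f'(u)-f'(0))u_x+F$. We have $u_k^2u_{j,x}^2\le p|u_x|$ for $k\ne j$, and $\int|u_x|^4\le C\|u\|_{L^\infty}^2\int|u_{xx}|^2$. Hence
\[
\|\Xi-Au_{xx}\|_{L^2}^2\le C\ep_2^2\int|u_{xx}|^2+C\sum_j\int u_j^2u_{j,x}^2+CJ .
\]

Now let $e_j=\Theta_j+\alpha u_{j,x}^2$, with a small fixed $\alpha>0$, and use the notation of Lemma \ref{glimm}. Then $e_j\simeq\xi_j^2$ and $P\simeq\int p^2$. Since $A$ is positive definite, the two balance laws give
\begin{gather}
\dot\cF+c\cD\le CJ,\qquad\|\Xi\|_{L^2}^2+\sum_j\|s_j\|_{L^1}\le C(\cD+J),\label{F}\\
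|\Phi_j|\le C(\xi_j^{3/2}|\xi|+\xi_j|\Xi|).\notag
\end{gather}

\noindent\textbf{The potential.} Since $\|\xi\|_{L^2}^2\le C\cF$ and $\|\xi_x\|_{L^2}^2\le C\cD$, we have
\begin{equation}\label{xi}
\|\xi\|_{L^\infty}^4\le C\cF\cD,\qquad\int|\xi|^6\le C\cF^2\cD,\qquad\int|u|^{10}\le C\cN\cF\cD .
\end{equation}
For $j\ne k$ we have $|\Phi_j|e_k\le Cp^{3/2}|\xi|^{3/2}+C|\xi|^3|\Xi|$. By Young's inequality and \eqref{xi},
\[
\sum_{j\ne k}\int|\Phi_j|e_k\le\gamma P+C\cF^2\cD+C\cF(\cD+J).
\]
As long as $\cF\le1$, Lemma \ref{glimm} thus gives
\begin{equation}\label{Q}
\dot Q+\gamma P\le C\cF(\cD+J).
\end{equation}

Let $\mathcal L=\cF^2+\alpha'Q\simeq\cF^2$, with a small fixed $\alpha'>0$. By \eqref{F} and \eqref{Q},
\[
\dot{\mathcal L}+c(\cF\cD+P)\le C\cF J .
\]
By $\|u_x\|_{L^2}^2\le D$, \eqref{xi} and \eqref{sob},
\[
J\le C\bigl(\cN D(P+\cF\cD)\bigr)^{1/2}+\Upsilon,\qquad\Upsilon=\cN D^{1/2}\|F\|_{L^2}+\|F\|_{L^2}^2+\de^2D .
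\]
Young's inequality absorbs $P+\cF\cD$ and leaves
\[
\dot{\mathcal L}\le C\cN D\,\mathcal L+C\Upsilon\mathcal L^{1/2}.
\]
This is a linear inequality for $\mathcal L^{1/2}$. We know that $\int D\,dt\le\cN$. Lemma \ref{planar} gives $\int_{t_0}^T\Upsilon\,dt\le C\cN^2\sqrt\ep$, and the choice of $t_0$ gives $\cF(t_0)\le C\ep\cN$. By Gronwall's lemma, $\cF\le Ce^{C\cN^2}\sqrt\ep$ as long as $\cF\le1$. For large $C_0$ this bound is less than $1$, so it holds on all of $[t_0,T]$.
\end{proof}

By Lemmas \ref{planar} and \ref{L4},
\[
\mathcal A(T)\le C\bigl(\de+\|u(T)\|_{L^4}+\|\nabla_yU(T)\|_{L^2}\bigr)\le Ce^{C(1+E_0)^2}\ep^{1/8}.
\]
This is less than $\ep_2$ when $C_0$ is large, which contradicts the definition of $T$. Proposition \ref{amp} is proved.

\section{Appendix}
\subsection{Proof of Proposition \ref{local}}
1) We use the method of Alt--Luckhaus \cite{AL}. Take a family in $C_c^\infty(\Omega;\R^n)$ whose span is dense in $H^1$. Solve the Galerkin system in which $v=\eta'(U)-\eta'(U^\sharp)$ and the test functions lie in the span of its first $N$ members. The initial values are chosen to converge in $L^2$. The mass matrix is positive definite, and $|v|\simeq|U-U^\sharp|$. Testing with $v$ gives
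\[
\frac d{dt}\int\eta(U|U^\sharp)+c\|\nabla v\|_{L^2}^2\le C(1+\|v\|_{L^2}^2).
\]
Integrating the equation over $(t,t+s)$ and testing with $v(t+s)-v(t)$ gives
\[
\int_0^T\|v(t+s)-v(t)\|_{L^2}^2dt\le C_Ts .
\]
So a subsequence converges strongly in $L^2_{loc}$, and its gradients converge weakly. The limit solves \eqref{sys}. Locally in time it has $U-U^\sharp\in L^2_tH^1$ and $\p_tU\in L^2_tH^{-1}$, hence $U-U^\sharp\in C_tL^2$.

\smallskip
2) We use the blow-up argument of partial regularity theory \cite{GG}. Let $U_s$ and $\mathsf E(s)$ be the means of $U$ and of $|U-U_s|^2$ over $\cQ_s$. Testing with $\eta'(U)-\eta'(U_s)$ times the square of a cutoff gives, for $s\le1$,
\[
\int_{\cQ_{s/2}}|\nabla U|^2\le Cs^{-2}\int_{\cQ_s}|U-U_s|^2 .
\]
We claim that there are $\vartheta\in(0,\frac14)$ and $\ep'\in(0,\frac14)$ such that
\[
\max\{s,|U_s|,\mathsf E(s)\}\le\ep'\quad\Longrightarrow\quad\mathsf E(\vartheta s)\le\vartheta\mathsf E(s).
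\]
If not, take counterexamples with $\ep'\to0$, and rescale $(U-U_s)/\mathsf E(s)^{1/2}$ to $\cQ_1$. On $\cQ_{1/2}$ these functions are bounded in $L^2H^1$, and their time derivatives are bounded in $L^2H^{-1}$. A subsequence converges in $L^2(\cQ_{1/2})$. Since $A_j(U)\to B_j(0)$ boundedly and in measure, the limit solves $\p_tz=\sum_jB_j(0)\p_j^2z$. Its mean square oscillation on $\cQ_\vartheta$ is at most $C\vartheta^2$. This is a contradiction if $C\vartheta<1$.

If $\ep_1$ is small, the claim can be iterated at every point of $\cQ_{3s/4}$, starting from the radius $\ep's$. Indeed, the successive changes of the mean add up to $O(\varepsilon)$. Campanato's criterion then bounds the scaled parabolic $C^{1/2}$ norm of $U$ by $C\varepsilon$. Now \eqref{sys} is a linear homogeneous strongly parabolic system for $U$ with H\"older coefficients. Repeated use of Schauder estimates finishes the proof.

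\smallskip
3) The difference $z$ of the two solutions satisfies $z(0)=0$ and
\[
\p_tz-\sum_jB_j(0)\p_j^2z=\operatorname{div}\mathsf G,\qquad|\mathsf G|\le C\ep_0|\nabla z|+C(1+\ep_0t^{-1/2})|z| .
\]
By the definition of weak solutions, $\mathsf G\in L^2((0,T)\times\Omega)$. In Fourier variables,
\[
|\hat z(t,k)|\le C\int_0^t|k|e^{-c|k|^2(t-s)}|\hat{\mathsf G}(s,k)|\,ds .
\]
The kernel is at most $C(t-s)^{-1/2}$. By Schur's test, $t^{-1/2}(t-s)^{-1/2}\mathbf 1_{\{s<t\}}$ defines a bounded operator on $L^2(0,\infty)$. With Young's inequality for the gradient, we obtain, in $L^2((0,T)\times\Omega)$,
\[
\|\nabla z\|+\|t^{-1/2}z\|\le C\|\mathsf G\|\le C(\ep_0+\sqrt T)\bigl(\|\nabla z\|+\|t^{-1/2}z\|\bigr).
\]
So $z=0$ on a time interval of fixed length, and the argument can be repeated.

\subsection{Proof of Proposition \ref{propR}}
Write $U-V=\sum_j\alpha_jr_j(V)$. The $r_j(V)$ are orthogonal for $\eta''(V)$. Taylor's formula and genuine nonlinearity give
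\begin{align*}
q(U;V)-\la_n(V)\eta(U|V)&\le-c\sum_{j<n}\alpha_j^2+C|\alpha|^3,\\
\eta''(V)r_n(V)\cdot f(U|V)&\ge c\alpha_n^2-C\sum_{j<n}\alpha_j^2-C|\alpha|^3 .
\end{align*}
Take $\La_n$ large and then the ball small. This proves $(R_n)$. The same argument with $-\La_1$ large proves $(R_1)$.

For the Euler flux, let $U$ and $V$ have densities $\varrho,\tilde\varrho$ and velocities $\mathsf u,\tilde{\mathsf u}$, and let $\mathsf p$ be the pressure. The mass flux is linear in $U$. Along an acoustic eigenvector $r_i$, the tangential velocity is constant and $\mathsf u_1$ increases. Hence
\[
\eta''(V)r_i(V)\cdot f(U|V)=(r_i\cdot\nabla\mathsf u_1)(V)\bigl(\varrho|\mathsf u_1-\tilde{\mathsf u}_1|^2+\mathsf p(\varrho|\tilde\varrho)\bigr)\ge0
\]
by the convexity of $\mathsf p$. So $(R_i)$ holds with $\La_i=0$.

\end{document}
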